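\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfi}[thm]{Definition}
\newtheorem{cst}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}
\def\R{{\bf R}}
\def\Cl{{\rm Cl}}
\def\H{{\cal H}}
\def\E{{\cal E}}
\def\Ri{{\cal R}^{\rm inv}}
\def\BB{{\mathbb B}}
\def\DD{{\mathbb D}}
\def\e{\varepsilon}
\def\op{{\rm op}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\inddiff}{inddiff}
\DeclareMathOperator{\crn}{cor}

\title{Invertible Dirac operators, $C^*$-index, and families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that in dimension $n\ge3$ the $C^*$-index is the only obstruction to the existence of a Riemannian metric with invertible Dirac operator. This holds for every fundamental group and every $C^*$-completion $A$ of its group ring, for actions of finite groups, and for families. Consequently, the $k$-th homotopy group of the space of such metrics, if this space is non-empty, is $KO_{n+k+1}(A)$. As an application we find all modules that occur as spaces of harmonic spinors on a closed spin manifold. In particular, their dimension is unbounded.
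\end{abstract}

\tableofcontents

\section{Introduction}

In geometry the index of elliptic operators over $C^*$-algebras serves above all as an obstruction. Suppose that the Dirac operator of a closed spin manifold with fundamental group $\pi$, twisted by the Mishchenko bundle, is invertible, as it is for positive scalar curvature. Then its index in $KO_n(C^*\pi)$ is zero \cite{Ros}. Such indices are computed by the theorem of Mishchenko and Fomenko \cite{MF}. Troitsky \cite{Tro} extended this theorem to compact groups acting both on the manifold and on the algebra, and applied it to families.

These theorems do not say what follows when the index vanishes. A metric of positive scalar curvature need not exist \cite{Sch}. The operator can be made invertible by a non-local compact perturbation \cite{MP,LP}, but the result is no longer a Dirac operator. We show that such a perturbation can always be replaced by a change of the metric.

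Let a discrete group $\Gamma$ act properly, effectively and cocompactly on a connected spin manifold $M$ of dimension $n\ge 3$, and on its spin structure. Let $A$ be the real $C^*$-algebra generated by an orthogonal representation of $\Gamma$, for instance the reduced or the maximal group algebra. Denote by $\Ri$ the space of invariant metrics whose Dirac operator is invertible over $A$. Our results are the following.
\begin{enumerate}
\item $\Ri$ is non-empty if and only if the index $\alpha(M)\in KO_n(A)$ is zero (Theorem~\ref{main1}).
\item In this case the index of families gives bijections $\pi_k(\Ri)\to KO_{n+k+1}(A)$ for all $k\ge0$ (Theorem~\ref{main2}).
\item On a closed manifold every Clifford module allowed by the index theorem is the space of harmonic spinors of some metric (Theorem~\ref{main3}).
\end{enumerate}

For $\Gamma=1$ the first statement is a theorem of Ammann, Dahl and Humbert \cite{ADH}, who completed the work of B\"ar and Dahl \cite{BD}. They also realized the smallest module in the third statement. To our knowledge, the second and third statements are new even for spheres. Disconnectedness of $\Ri$ in certain dimensions was proved in \cite{Hit,Dahl}, and connectedness in dimension four in \cite{AD}. For $n\ge6$ and $\Gamma=1$, if $M$ has a metric of positive scalar curvature, families of such metrics already give non-zero indices in all possible degrees \cite{BERW}. The question whether every spin manifold of dimension at least three has metrics with harmonic spinors, and with arbitrarily many of them, goes back to Hitchin \cite{Hit}. A non-zero kernel was obtained in \cite{Hit,Bar} in certain dimensions and in \cite{CSS} for all $n\ge6$.

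The proof imitates a compact perturbation by a large number of tiny handles. Each handle is then cancelled by opening it along a thin tube, and this does not affect invertibility. For the Laplace operator, it is known from homogenization theory that small handles produce non-local terms \cite{BK}. The harmlessness of surgery in codimension two is the main idea of \cite{ADH}. Our uniform estimate for the tubes comes from the invertible double \cite[Ch.~9]{BW}, and the fixed point argument of the last section is in the spirit of \cite{CdV}. For Clifford-linear Dirac operators we refer to \cite{LM}, and for Hilbert modules and $KK$-theory to \cite{Kas,Bl}.

\section{Dirac operators and their indices}

Let $\Cl$ be the real Clifford algebra of $\R^n$, with $v^2=-|v|^2$ and $v^*=-v$. For a unit vector $u$ the reflection in $u^\perp$ is $v\mapsto uvu$.

Let $M$ and $\Gamma$ be as in the Introduction. The action preserves orientation, so the points with non-trivial stabilizer form a locally finite union of submanifolds of codimension at least two. Its complement $M_0$ is connected and has full measure. Metrics and cut-off functions on $M$ are $\Gamma$-invariant, and their supports are measured in $M/\Gamma$.

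Let $\H$ be the real Hilbert space of the representation which generates $A$, and put $B=A\otimes\Cl$. Let $S$ be the spinor bundle with fiber $\Cl$. The completion of $C_c(M,S)$ is a graded Hilbert $B$-module $E$. The space $E\otimes_A\H$ is the space $L^2$ of equivariant square integrable sections of $S\otimes\H$, and $H^1$ denotes the corresponding Sobolev space. The Sobolev and Poincar\'e inequalities hold for $\H$-valued functions.

We identify the spinor bundles of different metrics as in \cite{BG}, with the scalar factor which makes the identification an $L^2$-isometry. Thus $E$, $L^2$ and $H^1$ do not depend on the metric. For a smooth metric $g$ the Dirac operator $D_g$ is an odd regular self-adjoint operator on $E$ with compact resolvent \cite{MF,BCH}.

We also need {\em rough\/} metrics, by which we mean metrics of class $W^{1,n+1}_{\rm loc}$, with the corresponding topology. Lipschitz metrics are rough. Locally $D_g=\sum a^i\partial_i+b$, where the $a^i$ are smooth functions of $g$ and $b$ is linear in the first derivatives of $g$. By the Sobolev inequality, $D_g:H^1\to L^2$ is defined for rough $g$, is symmetric, and depends on $g$ continuously in norm.

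\begin{dfi}
An operator on a graded Hilbert module is {\em admissible\/} if it is odd and self-adjoint. An {\em extended Dirac operator\/} is
$$
P=(D_g\oplus0)+T,
$$
where $N$ is a graded finitely generated projective Hilbert $B$-module and $T$ is an admissible compact operator on $E\oplus N$. It is {\em invertible\/} if it maps $H^1\oplus(N\otimes_A\H)$ bijectively onto $L^2\oplus(N\otimes_A\H)$. The compression of $P^{-1}$ to $N\otimes_A\H$ is then called the {\em corner\/} $\crn P$. We say that $T$ {\em vanishes on\/} an invariant set $Z$ if $T(1_Z\oplus0)=0$.
\end{dfi}

For smooth $g$ this is the same as invertibility over $B$, because $A$ acts faithfully on $\H$. The space $\Ri$ consists of the smooth metrics with invertible $D_g$ and has the $C^\infty$ topology. The next lemma does not use the connectedness of $M$.

\begin{lem}\label{basic}
{\bf 1.} Invertibility is an open condition on $(g,T)$, and the corner is continuous. In a compact family of invertible operators the rough metrics can be replaced by arbitrarily close smooth ones.

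{\bf 2.} If $P$ is surjective, then it is invertible.

{\bf 3.} A conformal change of $g$ on a set where $T$ vanishes affects neither invertibility nor the corner.
\end{lem}

\begin{proof}
Item 1 follows from norm continuity and mollification, and item 2 from symmetry. For item 3, under our identification $D_{e^{2u}g}=e^{-u/2}D_ge^{-u/2}$. Hence $P$ is multiplied on both sides by $e^{-u/2}\oplus1$.
\end{proof}

\begin{lem}\label{weak}
Let $P$ run through a compact family of invertible extended Dirac operators with smooth metrics. For $C_1,\eta>0$ there is $\e>0$ with the following property. If $R$ is a symmetric operator on $L^2$ with
$$
\|R\|\le C_1,\qquad |\langle Ru,v\rangle|\le\e\|u\|_{H^1}\|v\|_{H^1},
$$
then $P+R$ is invertible and $\|(P+R)^{-1}-P^{-1}\|<\eta$ in the $L^2$ operator norm.
\end{lem}

\begin{proof}
The spectral projection of $P$ for $[-\Lambda,\Lambda]$ has norm at most $C\Lambda$ as a map to $H^1$, for $\Lambda\ge1$. Hence $R'=|P|^{-1/2}R|P|^{-1/2}$ has norm at most $C(\e\Lambda^2+C_1\Lambda^{-1/2})$. This is small if we choose first $\Lambda$ and then $\e$. It remains to write $P+R=|P|^{1/2}({\rm sign}\,P+R')|P|^{1/2}$.
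\end{proof}

Let $X$ be a closed $k$-disc. For $k=0$ it is a point and $\partial X=\emptyset$. A continuous family $P_t$, $t\in X$, with smooth metrics, invertible on $\partial X$, has an index
$$
\ind P\in KK(\R,C_0({\rm int}\,X)\otimes B)=KO_{n+k}(A).
$$
So does a family of admissible operators on $N$ alone, invertible on $\partial X$. The index is additive and homotopy invariant, and it is zero if all $P_t$ are invertible. For $k=0$ we put $\alpha(M)=\ind D_g$.

\begin{dfi}
The space of all metrics is convex. Hence a map $S^k\to\Ri$ extends to a family $g_t$ over the $(k+1)$-disc, uniquely up to homotopy. The index of $D_{g_t}$ defines the {\em index difference\/} \cite{Hit}
$$
\inddiff:\pi_k(\Ri,g_0)\to KO_{n+k+1}(A).
$$
For $k\ge1$ it is a homomorphism. For $k=0$ it sends $g$ to the index of a path from $g_0$ to $g$, and this index is additive under concatenation of paths.
\end{dfi}

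\section{Invertible perturbations}

The results of this section are real versions of facts known from \cite{MP,LP}. We prove them in the form needed below. The superscript ``op'' denotes the opposite grading. Put $N_m=(B\oplus B^{\op})^m$, and let $\sigma$ be the admissible symmetry of $N_m$ which exchanges the two summands in each pair.

\begin{lem}\label{kk}
Let $Z$ be a second countable locally compact space and $J=C_0(Z)\otimes B$. Let $(\E,F)$ be a self-adjoint Kasparov $(\R,J)$-cycle with zero class. Then for some $m$ there is an admissible compact operator $T$ on $\E\oplus C_0(Z,N_m)$ such that $(F\oplus\sigma)+T$ is invertible.
\end{lem}

\begin{proof}
A cycle with zero class becomes operator homotopic to a degenerate cycle after the addition of a degenerate cycle $(\E_1,G)$; see \cite[\S6]{Kas} or \cite[18.5.3]{Bl}. The sum $(\E_1,G)\oplus(\E_1,-G)$ is isomorphic to $\E_1\oplus\E_1^{\op}$ with the exchange operator. By the stabilization theorem we may therefore assume that $(\E_1,G)$ is the countable sum of copies of $(J\oplus J^{\op},\sigma)$.

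Modulo compact operators, the homotopy is a path of odd self-adjoint unitaries. Its ends are conjugate by an even unitary from the identity component, and such a unitary lifts. Hence $(F\oplus G)+T$ is a symmetry for some admissible compact $T$. It remains to approximate $T$ by its compression to $\E\oplus C_0(Z,N_m)$.
\end{proof}

The auxiliary module $N_m$ can be absorbed by rapidly oscillating spinors.

\begin{lem}\label{absorb}
Let $g_t$, $t\in X$, be smooth metrics. Let $T_t$ be a continuous family of admissible compact operators on $E\oplus N_m\oplus N$ such that $Q_t=(D_{g_t}\oplus\sigma\oplus0)+T_t$ is invertible. Then there is a continuous family of even maps $w_t:N_m\to E$ such that
$$
(D_{g_t}\oplus0)+W_tT_tW_t^*,\qquad W_t(\psi,x,y)=(\psi+w_tx,y),
$$
is invertible on $E\oplus N$.
\end{lem}

\begin{proof}
We omit $t$; all estimates are uniform in it. Take a small open set in $M_0$, disjoint from its translates. On it choose a spin frame $f$, regarded as an even section of $S$, a bump function $\chi$, and a smooth distance function $\varphi$ from a nearby point. The sections
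$$
a=\chi\cos(\lambda\varphi)f,\qquad b=-\chi\sin(\lambda\varphi)\,\nabla\varphi\cdot f
$$
satisfy $Da=\lambda b+O(1)$ and $Db=\lambda a+O(1)$ as $\lambda\to\infty$. Their Gram matrix is a fixed positive scalar up to $O(\lambda^{-1})$. Taking $m$ pairs with disjoint supports and orthonormalizing them, we get an even isometry $v:N_m\to E$ with $Dv=\lambda v\sigma+O(1)$.

Let $Q'$ be the compression of $Q$ to $(1-vv^*)E\oplus N_m\oplus N$. The block of $Q$ on $vN_m$ is $\lambda\sigma+O(1)$, and the off-diagonal blocks are $O(1)$. So the Schur complement of this block is $Q'+O(\lambda^{-1})$. Its inverse is a compression of $Q^{-1}$. Thus $Q'$ has a uniformly bounded inverse for large $\lambda$.

Put $w=\lambda^{1/2}v$. The map $V(\psi,x,y)=(\psi+\lambda^{-1/2}vx,y)$ is an isomorphism from the module of $Q'$ onto $E\oplus N$, and $W^*V$ is the inclusion up to $O(\lambda^{-1/2})$. Therefore
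$$
V^*\bigl((D\oplus0)+WTW^*\bigr)V=Q'+O(\lambda^{-1/2}),
$$
which is invertible for large $\lambda$.
\end{proof}

\begin{prop}\label{perturb}
Let $g_t$, $t\in X$, be smooth metrics. Suppose that $D_{g_t}$ is invertible on $\partial X$ and has zero index. Then there is a continuous family of admissible compact operators $K_t$, zero on $\partial X$, such that all $D_{g_t}+K_t$ are invertible.
\end{prop}

\begin{proof}
Let $a>0$ be smaller than the spectral gap on $\partial X$. Put $h_t=\max(|D_{g_t}|,a)^{1/2}$ and $F_t=D_{g_t}h_t^{-2}$. Lemma~\ref{kk} with $Z={\rm int}\,X$ gives $T_t$, zero on $\partial X$, such that $(F_t\oplus\sigma)+T_t$ is invertible. This remains true if we multiply $T_t$ on both sides by $\zeta(D_{g_t})\oplus1$, where $\zeta$ is an even cut-off function equal to $1$ on a large interval. Now multiply the whole operator on both sides by $h_t\oplus1$. We obtain an invertible compact perturbation of $D_{g_t}\oplus\sigma$. Apply Lemma~\ref{absorb} with $N=0$.
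\end{proof}

\begin{lem}\label{finite}
Let $k=\dim X\ge1$ and $t_0\in\partial X$. Every $x\in KO_{n+k}(A)$ is the index of a family $L_t$ of admissible operators on some $N_m$, invertible on $\partial X$, with $L_{t_0}=\sigma$.
\end{lem}

\begin{proof}
Represent $-x$ by a cycle $(\E,F)$ over $C_0({\rm int}\,X)\otimes B$. Regard it as a cycle over the contractible algebra $C_0(X\setminus t_0)\otimes B$ and apply Lemma~\ref{kk}. Let $L=\sigma+T_{22}$ be the lower diagonal block of the resulting operator. It is invertible on $\partial X$, since the fibers of $\E$ vanish there. Over ${\rm int}\,X$ the operator $F\oplus L$ is a compact perturbation of an invertible one. Hence $-x+\ind L=0$.
\end{proof}

\section{Gluing along a domain}\label{glue}

Let $O\subset\R^n$ be a bounded open set with smooth boundary and outer unit normal $\nu$. It may be disconnected or empty. Glue two copies of $\R^n\setminus O$ along $\partial O$. The result has a Lipschitz metric. A spinor on it is a pair of $\Cl$-valued functions $\psi=(\psi_1,\psi_2)$ on $\R^n\setminus O$, and the gluing condition and the Dirac operator are
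\begin{equation}\label{double}
\psi_2=\nu\psi_1\ \mbox{ on }\partial O,\qquad \DD\psi=(D\psi_1,-D\psi_2),
\end{equation}
where $D=\sum e_i\partial_i$. Indeed, on the second copy use the oriented frame $(-e_1,e_2,\dots,e_n)$, and let $\psi_2$ be $e_1$ times the component of the spinor in this frame. Clifford multiplication by $v$ then becomes multiplication by $-v$. The two frames differ along $\partial O$ by $e_1^{-1}\nu\in{\rm Spin}(n)$.

Fix a large ball $V$ containing the closures of all domains considered. We call $O$ {\em tame\/} if almost every line parallel to a coordinate axis meets $\partial O$ in at most $m_0$ points. Here $m_0$ is a constant, large enough for Construction~\ref{domains} below. Integrating along these lines and using $\sum|\nu_i|\ge1$, we get
\begin{equation}\label{trace}
\|u\|_{L^2(\partial O)}\le C\|u\|_{H^1(\R^n)}
\end{equation}
with the same $C$ for all tame $O$.

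\begin{lem}\label{green}
Let $h$ be a pair of $L^2$ functions supported in $\overline V\setminus O$. There is a unique $H^1_{\rm loc}$ spinor $\psi=G_Oh$ on the double which tends to zero at infinity and satisfies $\DD\psi=h$. Extended by zero on $O$, the operators $G_O$ on $L^2(V)^2$ are symmetric and uniformly bounded for tame $O$.
\end{lem}

\begin{proof}
Let $\psi$ be such a solution, extended by zero. By the Cauchy formula, $\psi_j$ is the convolution of the fundamental solution ${\rm const}\cdot z/|z|^n$ with $\pm h_j+\nu\psi_j\delta_{\partial O}$. In particular $\psi=O(|z|^{1-n})$. This convolution maps $L^2(V)$ to $H^1_{\rm loc}$, so by duality and (\ref{trace})
$$
\|\psi\|_{L^2(V)}\le C(\|h\|+\|\psi\|_{L^2(\partial O)}).
$$
On the other hand, Green's formula and (\ref{double}) give
$$
\int_{\partial O}|\psi_1|^2=\int_{\partial O}\langle\nu\psi_1,\psi_2\rangle
=|\langle h_1,\psi_2\rangle+\langle\psi_1,h_2\rangle|\le\|h\|\,\|\psi\|_{L^2(V)}.
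$$
Together these give $\|\psi\|_{L^2(V)}+\|\psi\|_{L^2(\partial O)}\le C\|h\|$, and hence uniqueness.

For existence, compactify both copies conformally. The Dirac operator of a rough metric on a closed manifold satisfies the elliptic estimate, since its leading coefficients are continuous. Deforming the metric to a smooth one, we see that it is Fredholm of index zero. It is injective by uniqueness, hence surjective. The symmetry of $G_O$ follows from Green's formula.
\end{proof}

Fix a segment $\ell\subset V$. We write $O_l\to O$ if for each compact set disjoint from $\ell$ there are diffeomorphisms, supported in $V$ and tending to the identity in $C^\infty$, which carry $O$ to $O_l$ near this set.

\begin{lem}\label{conv}
Let $O_l\subset O'_l$ be tame domains with $O_l\to O$ and $O'_l\to O$. Let $Z\subset V$ be a compact set disjoint from $\overline O\cup\ell$. Then
$$
\|(G_{O'_l}-G_{O_l})h\|_{L^2(Z)}\le o(1)\|h\|
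$$
uniformly for $h\in L^2(V)^2$ vanishing on $O_l'$.
\end{lem}

\begin{proof}
We show first that $G_{O_l}\to G_O$ strongly. Since $n\ge3$, a segment has zero capacity. Thus $G_Oh$ can be approximated in $H^1$ by spinors $\psi$ on the double which vanish near $\ell$ and are unchanged outside $V$. Transport such a $\psi$ by the diffeomorphisms, and restore the gluing condition by multiplying its second component by a function which tends to $1$ in $C^1$. We get spinors $\psi_l$ on the doubles for $O_l$ with $\psi_l\to\psi$ and $\DD\psi_l\to\DD\psi$ in $L^2(V)^2$. Since $\psi_l=G_{O_l}\DD\psi_l$, strong convergence follows from the uniform bound in Lemma~\ref{green}. The same applies to $O'_l$.

Now let $h_l$ be a bounded sequence with $h_l=0$ on $O'_l$, and put $w_l=(G_{O'_l}-G_{O_l})h_l$. By symmetry and strong convergence, $w_l\to0$ weakly. For large $l$ we have $\DD w_l=0$ on a fixed neighborhood of $Z$. By elliptic regularity $w_l\to0$ uniformly on $Z$.
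\end{proof}

These are estimates of operator norms between Hilbert spaces. They remain valid after tensoring with the identity of $\H$.

\begin{cst}\label{PO}
A {\em chart\/} is an orientation preserving embedding $j:U\to M_0$ of an open set $U\subset V$, whose image is disjoint from its translates, together with a lift of the coordinate frame to the spin structure. Let $\Sigma=\R^n\cup\infty$ carry a smooth conformally round metric which is Euclidean on $V$.

Let $P$ be an extended Dirac operator and $\overline O\subset U$. Suppose that near $\overline O$ the metric is Euclidean in the chart and $T$ vanishes. Remove $j(O)$ from $M$, glue in $\Sigma\setminus O$ by the rule (\ref{double}), and do the same for all translates. Keeping $T$, we get an extended Dirac operator $P_O$ on the new manifold. We use the same notation for a finite system of charts with disjoint images in $M_0/\Gamma$, with one domain and one sphere for each chart.
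\end{cst}

\begin{prop}\label{tubes}
Let $P^l$ be extended Dirac operators, each with a system of charts defined on $U$ and indexed by the same finite set. Suppose that in these charts the metrics are Euclidean and the compact parts vanish. In each chart let $O_l\subset O_l'$ be tame domains with a common limit $O$, where $\overline O\cup\ell\subset U$. If the $P^l_{O_l}$ have uniformly bounded inverses in $L^2$, then $P^l_{O'_l}$ is invertible for large $l$, and $\crn P^l_{O'_l}-\crn P^l_{O_l}\to0$.
\end{prop}

\begin{proof}
Choose $\chi,\chi_1\in C_c^\infty(U)$ with $\chi=1$ near $\overline O\cup\ell$ and $\chi_1=1$ near the support of $\chi$. Let $f$ be a right-hand side for $P^l_{O'_l}$. Extend it by zero and put $u=(P^l_{O_l})^{-1}f$.

In each chart $\chi_1u$ is a compactly supported spinor on the double. So $\chi_1u=G_{O_l}h$, where $h=\DD(\chi_1u)$ vanishes on $O_l'$ and $\|h\|\le C\|f\|$. Put $w=(G_{O'_l}-G_{O_l})h$, and outside $O'_l$ replace $u$ by $u+\chi w$. The result $u'$ satisfies the gluing condition on $\partial O'_l$, and
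$$
P^l_{O'_l}u'=f+R_lf,
$$
where $R_lf$ consists of the terms $\pm\nabla\chi\cdot w$. By Lemma~\ref{conv}, $\|R_l\|\to0$. Hence $P^l_{O'_l}$ is surjective, with inverse $f\mapsto u'$ precomposed with $(1+R_l)^{-1}$. The statement on corners follows, since $u$ and $u'$ have the same component in $N$.
\end{proof}

\section{Handles}

Fix $\delta>0$. In $\R^n$ put
$$
e=e_1,\qquad d=3\delta,\qquad p=0,\qquad q=de,\qquad \ell=[-\delta/2,\,d+\delta/2]\,e.
$$
Let $R$ be the reflection in the hyperplane $\Pi$ which bisects $[p,q]$. For $0\le r\le\delta/4$ let $O(r)=\BB(p,r)\cup\BB(q,r)$ be the union of two balls; thus $O(0)=\emptyset$. For $r>0$, gluing along $O(r)$ attaches a handle to $M$. Put
$$
\rho=r^2/d,\qquad p'=p+\rho e,\qquad \omega={\rm vol}\,S^{n-1}.
$$

Let $\chi$ be a radial decreasing cut-off function about $p'$, equal to $1$ up to the radius $\delta/4$ and to $0$ beyond $\delta/2$, with $|\nabla\chi|\le C/\delta$. Then
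$$
\beta_p(z)=\frac{|\nabla\chi(z)|}{\omega|z-p'|^{n-1}},\qquad \beta_q=\beta_p\circ R
$$
are probability densities, bounded by $C\delta^{-n}$ and supported in $\BB(p,\delta)$ and $\BB(q,\delta)$. Write $\beta^*u=\int\beta u$. In a chart which is Euclidean on these two balls, define the admissible compact operator
\begin{equation}\label{Kr}
K(r)=\omega\rho^{n-1}\bigl(\beta_p\,e\,\beta_q^*-\beta_q\,e\,\beta_p^*\bigr).
\end{equation}
For a system of charts and radii $r=(r_i)$, let $K(r)$ be the sum of these operators. The next proposition says that the handles act as $K(r)$, with an error independent of their number.

\begin{prop}\label{handles}
For $C_0,\eta>0$ there is $\e_0>0$, depending only on $C_0$, $\eta$ and $n$, with the following property. Consider an extended Dirac operator $P$ and a system of charts such that, on all the balls $\BB(p,\delta)$ and $\BB(q,\delta)$, the metric is Euclidean and $T$ vanishes. Suppose that $P'=P+K(r)$ is invertible and
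\begin{equation}\label{C0}
\|u\|^2+\sum_{\rm balls}\|\nabla u\|^2\le C_0^2\|P'u\|^2 .
\end{equation}
If all $\rho_i\le\e_0\delta$, then $P_{O(r)}$ is invertible and $\|\crn P_{O(r)}-\crn P'\|<\eta$.
\end{prop}

\begin{proof}
A chart with $r_i=0$ contributes a separate sphere, whose Dirac operator is invertible. Consider a chart with $r>0$.

{\em A conformal change.} Cut $\Sigma\setminus O(r)$ along $\Pi$. The inversion in $\partial\BB(p,r)$ maps the half adjacent to this sphere onto $\BB(p,r)\setminus\BB(p',\rho)$. It takes a spinor $\psi_2$ at $z$ to
$$
(|z-p|/r)^{n-1}\,u_p^{-1}\psi_2(z),\qquad u_p=(z-p)/|z-p|.
$$
By (\ref{double}), this continues the spinor on $M$ into the ball. Do the same at $q$.

A point $z\in\Pi$ has images $a\in\partial\BB(p',\rho)$ and $Ra$. For this point $u_q=eu_pe$, and the outer normal of $\BB(p',\rho)$ at $a$ is $\nu=2\langle u_p,e\rangle u_p-e=-u_peu_p$. Thus $u_q^{-1}u_p=e\nu$. By Lemma~\ref{basic}, we may replace $P_{O(r)}$ by the operator $\widetilde P$ which is given by $P$ outside the balls $\BB(p',\rho)$ and $R\,\BB(p',\rho)$, with the gluing condition
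\begin{equation}\label{worm}
\psi(Ra)=e\,\nu(a)\,\psi(a),\qquad a\in\partial\BB(p',\rho).
\end{equation}
To a section $u$ assign the pair $u_1(z)=u(z)$, $u_2(z)=-e\,u(Rz)$ on $\BB(p,\delta)$. This turns (\ref{worm}) and $D$ into (\ref{double}) for the single ball $\BB(p',\rho)$.

{\em Correction of a section.} Let $u\in H^1$. We correct it so that it satisfies (\ref{worm}). Put $c_j=\beta_p^*u_j$ and
$$
w^0=\rho^{n-1}\frac{z-p'}{|z-p'|^n}\,(-c_2,\,c_1).
$$
Then $\DD w^0=0$. The pair $c+w^0$ satisfies the gluing condition, since $c_2+\nu c_1=\nu(c_1-\nu c_2)$. Moreover,
$$
\DD(\chi w^0)=\omega\rho^{n-1}\beta_p\,(-c_2,\,-c_1).
$$
As $c_1=\beta_p^*u$ and $c_2=-e\beta_q^*u$, this is exactly the pair assigned to $K(r)u$.

Next let $\zeta$ be a cut-off function equal to $1$ near $\BB(p',\rho)$, supported in $\BB(p',2\rho)$, with $|\nabla\zeta|\le C/\rho$. Put $h=\DD(\zeta(u-c))$. The Sobolev--Poincar\'e inequality on $\BB(p,\delta)$ gives $\|u-c\|_{L^{2n/(n-2)}}\le C\|\nabla u\|$. So $\|h\|\le C\|\nabla u\|$ by the H\"older inequality. The pair
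$$
w^1=G_{\BB(p',\rho)}h-\zeta(u-c)
$$
satisfies $\DD w^1=0$, and $u-c+w^1$ satisfies the gluing condition. Rescale Lemma~\ref{green} and the Cauchy formula from the unit ball. For $|z-p'|\ge3\rho$ this gives $|w^1(z)|\le C\rho^{n/2}|z-p'|^{1-n}\|h\|$. Therefore
$$
\|\DD(\chi w^1)\|\le C(\rho/\delta)^{n/2}\|\nabla u\|,
$$
where the last norm is taken over the two $\delta$-balls.

{\em Conclusion.} Let $f$ be a right-hand side for $\widetilde P$. Extend it by zero, put $u=(P')^{-1}f$, and add $\chi(w^0+w^1)$ to $u$ in every chart. We get $u'$ in the domain of $\widetilde P$, with the same component in $N$. The balls are disjoint and $T$ vanishes on them, so (\ref{C0}) gives
$$
\|\widetilde Pu'-f\|\le C\e_0^{n/2}C_0\|f\|.
$$
We conclude as in Proposition~\ref{tubes}.
\end{proof}

To undo the change of topology we join the two balls by a thin tube.

\begin{cst}\label{domains}
Write $z=(s,y)\in\R\times\R^{n-1}$. For small $\e>0$ and $0\le a\le\delta/4$ put
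$$
\mu(x,x')=\tfrac12\Bigl(x+x'+\sqrt{(x-x')^2+\e^8}\Bigr),\qquad f^0(s)=\e^2(s+\e)(d+\e-s),
$$
$$
f_a(s)=\mu\bigl(\mu(a^2-s^2,\ a^2-(s-d)^2),\ f^0(s)\bigr).
$$
As $a$ goes from $0$ to $-1$, let $f_a$ move linearly from $f_0$ to $f^0$, and then linearly to $\e^2-s^2$. Put
$$
O(\e,a)=\{\,|y|^2<f_a(s)\,\}.
$$
Each $f_a$ is either a concave quadratic polynomial, or is positive on $[0,d]$ with positive derivative for $s<0$ and negative derivative for $s>d$. So it is positive exactly on a bounded interval and has simple zeros at the ends. Thus $a\mapsto O(\e,a)$ is an isotopy of smooth balls, and $O(\e,-1)$ is round.

These domains are tame, because the $f_a$ are non-constant algebraic functions of bounded degree. With $a^+=\max(a,0)$ we have $O(\e,a)\supset O(a^+)$. Finally, $\mu$ exceeds the maximum by at most $\e^4/2$ and converges to it smoothly off the diagonal. Hence
\begin{equation}\label{limit}
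O(\e_l,a_l)\to O(a^+)\qquad\mbox{if }\ \e_l\to0,\ a_l\to a.
\end{equation}
\end{cst}

\begin{lem}\label{same}
Suppose that a smooth metric $g$ is Euclidean in a system of charts, and fix $\e$. Gluing along the domains $O(\e,a_i)$ gives the spin $\Gamma$-manifold $M$ with a rough metric, equal to $g$ outside these domains. This metric depends continuously on $g$, the charts and $(a_i)$. It is conformal to $g$ if all $a_i=-1$.
\end{lem}

\begin{proof}
Choose an ambient isotopy $\Psi_a$ which carries $O(\e,-1)$ to $O(\e,a)$ and unit normals to unit normals. Let $\iota$ be the inversion in $\partial O(\e,-1)$. Then $\Psi_a\iota\Psi_a^{-1}$ maps $\overline{O(\e,a)}$ onto $\Sigma\setminus O(\e,a)$. It fixes the boundary, where its differential is the reflection in the tangent plane. The pull-back of the metric of $\Sigma$ therefore fits together with $g$ to a continuous piecewise smooth metric. It has the stated properties. The two spin structures agree outside these balls, and the isomorphism extends over the balls because their boundaries are connected.
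\end{proof}

\section{An approximation theorem}

In the next theorem the perturbation $K_t$ is absorbed into the metric, while $T_t$ is carried along.

\begin{thm}\label{approx}
Let $X$ be a disc and let $g_t$, $t\in X$, be a continuous family of smooth metrics. Let $K_t$ and $T_t$ be continuous families of admissible compact operators on $E$ and on $E\oplus N$, such that
$$
P_t=\bigl((D_{g_t}+K_t)\oplus0\bigr)+T_t
$$
is invertible. Let $Y\subset X$ be a closed set on which $K_t=0$ and $T_t$ acts on $N$ alone. Then for every $\eta>0$ there are continuous families of smooth metrics $g'_t$ and of continuous functions $c_t:M\to[0,1]$ with the following properties.

{\bf 1.} The operator $P'_t=(D_{g'_t}\oplus0)+(c_t\oplus1)T_t(c_t\oplus1)$ is invertible, and $\|\crn P'_t-\crn P_t\|<\eta$.

{\bf 2.} The families $g|_Y$ and $g'|_Y$ are homotopic as maps into $\Ri$.
\end{thm}

\begin{proof}
We modify $P_t$ in several steps. Each step preserves invertibility and changes the corner by as little as we wish, uniformly in $t$.

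\smallskip
{\em Step 1. Elementary operators.} Take a coordinate cube $[0,1]^n\subset M_0$, a neighborhood of which embeds in $M_0/\Gamma$, and a smooth spin frame $f$ on this neighborhood. For each $g_t$ these data define an even element $a\in E$, continuous in $t$, by
$$
a^*\psi=\int_{[0,1]^n}f^{-1}\psi\,dx.
$$
The real span of such elements is dense in the even part of $E$. Indeed, $M_0$ has full measure, the cubes may be arbitrarily small, and ${\rm Spin}(n)$ spans the even part of $\Cl$. Hence the operators $aeb^*$, for two such elements $a$ and $b$, span a dense subspace of the odd compact operators. Replacing $f$ by $-f$ changes the sign of $a$. By a partition of unity on $X$ we may therefore assume that
$$
K_t=\sum_{\alpha=1}^m\kappa_\alpha(t)\,(a_\alpha e\,b_\alpha^*-b_\alpha e\,a_\alpha^*),
$$
where the $\kappa_\alpha\ge0$ are continuous and vanish on $Y$.

The operators $T_t$ are uniformly approximated by operators of finite rank built from bounded sections. So there is $v>0$ such that replacing $T_t$ by $(c\oplus1)T_t(c\oplus1)$ is a sufficiently small change whenever $0\le c\le1$ and the set $\{c\ne1\}$ has measure at most $v$.

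\smallskip
{\em Step 2. Pairs of points.} Let $L$ be a large integer. For each index $i=(\alpha,\mu,\mu')$ with $\mu,\mu'\in\{0,\dots,L-1\}^n$, consider the points
$$
x_i=\mu/L+\mu'/L^2,\qquad y_i=\mu'/L+\mu/L^2
$$
in the cubes of $a_\alpha$ and $b_\alpha$, respectively. They form $2m$ grids of mesh $L^{-2}$. Move them one at a time, each by at most $L^{-2}$, so that their images in $M_0/\Gamma$ become $\theta_0L^{-2}$-separated for all $g_t$. By a volume count this is possible with $\theta_0>0$ independent of $L$.

Put $\delta=\theta L^{-2}$. Here $\theta$ is independent of $L$, and so small that the $2\delta$-balls about our points are disjoint and have total measure less than $v/2$. The constants below may depend on $\theta$, but not on $L$.

Use the $g_t$-normal coordinates defined by the frame of $a_\alpha$ at $x_i$ and by the frame of $b_\alpha$ at $y_i$. Make the metric Euclidean in these coordinates up to the radius $5\delta/4$, leaving it unchanged beyond the radius $2\delta$. This changes it by $O(\delta)$ in $C^1$. Identify the balls about $x_i$ and $y_i$, with their spin frames, with the balls about $p$ and $q$. Define $r_i(t)$ by
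$$
\omega\rho_i^{n-1}=\kappa_\alpha(t)L^{-2n},\qquad \rho_i=r_i(t)^2/d.
$$
Then $r_i=0$ on $Y$, and $\rho_i/\delta=O(L^{-2/(n-1)})$ tends to zero.

\smallskip
{\em Step 3. Comparison of $K(r(t))$ with $K_t$.} The balls are disjoint, so (\ref{Kr}) gives $\|K(r(t))\|\le CL^{-2n}\delta^{-n}\le C$. We claim that
\begin{equation}\label{form}
|\langle(K(r(t))-K_t)\psi,\varphi\rangle|\le CL^{-1}\|\psi\|_{H^1}\|\varphi\|_{H^1}.
\end{equation}
Fix $\alpha$, and write $\varphi$ and $\psi$ in the frames of $a_\alpha$ and $b_\alpha$. On the small balls these frames differ from the Euclidean ones by $O(\delta)$, which does not affect (\ref{form}). Let $\varphi_\mu$ and $\psi_\mu$ be the mean values over the subcube $Q_\mu=\mu/L+[0,1/L]^n$. The ball about $x_i$ lies in the tripled cube $3Q_\mu$. By the Poincar\'e inequality,
$$
L^{-2n}\sum_{\mu,\mu'}|\beta_{x_i}^*\varphi-\varphi_\mu|^2\le C\sum_\mu\int_{3Q_\mu}|\varphi-\varphi_\mu|^2\le CL^{-2}\|\varphi\|^2_{H^1}.
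$$
The same estimate holds for $\beta^*_{y_i}\psi-\psi_{\mu'}$. Hence, up to the error allowed in (\ref{form}), the sum $L^{-2n}\sum_{\mu,\mu'}\langle e\beta_{y_i}^*\psi,\beta_{x_i}^*\varphi\rangle$ equals
$$
L^{-2n}\sum_{\mu,\mu'}\langle e\psi_{\mu'},\varphi_\mu\rangle=\langle e\,b_\alpha^*\psi,a_\alpha^*\varphi\rangle .
$$
Adding the adjoint term and summing over $\alpha$ proves (\ref{form}).

By Lemma~\ref{weak}, for large $L$ we may replace $K_t$ by $K(r(t))$. The norms $\|K(r(t))\|$ are bounded, so by the elliptic estimate the new inverses are bounded as maps to $H^1$ independently of $L$. Therefore the flattening of Step 2 is also harmless for large $L$, as is cutting off $T_t$ as in Step 1. After these changes (\ref{C0}) holds with a constant independent of $L$. Let $C_0$ be twice this constant. We now fix $L$ so large that Proposition~\ref{handles} applies with this $C_0$.

\smallskip
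{\em Step 4. Charts.} For one value of $t$, join the ball about $x_i$ to the ball about $y_i$ by an arc in $M_0$. Since $n\ge3$, the images of the arcs in $M_0/\Gamma$ can be taken embedded, disjoint, and disjoint from the other balls. Thicken the $i$-th arc to extend the two normal coordinate systems to an oriented embedding $j_i$ of a neighborhood of
$$
Z=\overline{\BB(p,\delta)}\cup\ell\cup\overline{\BB(q,\delta)}.
$$
A lift of its coordinate frame which agrees with the chosen spin frame at $x_i$ agrees with that at $y_i$ up to sign. A full turn of the normal framing along the arc changes this sign. So we may assume that the lift agrees with both. The isotopy extension theorem over the disc $X$ now gives such systems of charts $j_{i,t}$ for all $t$.

Compose $j_{i,t}$ with a map $(s,y)\mapsto(s+\langle\xi(s),y\rangle,\Xi(s)y)$, with $\Xi(s)$ positive definite, so that its differential becomes conformal along $\ell$. The vector $\xi$ and the matrix $\Xi$ are uniquely determined, and this map is the identity near the two balls. Along $\ell$ the metric is now $\lambda(s)^2|dz|^2$, with $\lambda=1$ near the balls.

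Replace the metric by $\lambda(s)^2|dz|^2$ on the tube $|y|<\tau$, interpolating on $\tau\le|y|\le2\tau$. The change is $O(\tau)$ in $C^0$, is bounded in $C^1$, and is supported in a set of measure $O(\tau^{n-1})$. So it tends to zero in the rough topology as $\tau\to0$. Denote the resulting metric by $\hat g_t$.

Choose $c_t$ to vanish on a neighborhood of the sets $j_{i,t}(Z)$, with $\{c_t\ne1\}$ of measure at most $v$. Then take $\tau$ so small that the tubes lie in this neighborhood and (\ref{C0}) holds for $\hat P_t+K(r(t))$, where
$$
\hat P_t=(D_{\hat g_t}\oplus0)+(c_t\oplus1)T_t(c_t\oplus1).
$$
By Proposition~\ref{handles}, the operator $(\hat P_t)_{O(r(t))}$ is invertible, and its corner is within $\eta/2$ of $\crn P_t$. By a conformal change near the tubes we make the metric Euclidean on a fixed neighborhood $U$ of $Z$ in every chart. By Lemma~\ref{basic} this preserves both conclusions. We keep the notation $\hat P_t$.

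\smallskip
{\em Step 5. Cancellation of the handles.} Consider the compact set of pairs $(t,a)$ with $a_i\in[-1,\delta/4]$ and $a_i^+=r_i(t)$. We claim that for small $\e$ all the operators $(\hat P_t)_{O(\e,a)}$ are invertible, with corners within $3\eta/4$ of $\crn P_t$.

Suppose that this fails along a sequence $\e_l\to0$, $(t_l,a_l)\to(t,a)$. Put $r'_{l,i}=r_i(t_l)$ if $r_i(t)>0$, and $r'_{l,i}=0$ otherwise. After identification by diffeomorphisms which tend to the identity, the operators $(\hat P_{t_l})_{O(r'_l)}$ converge in norm to $(\hat P_t)_{O(r(t))}$. So for large $l$ they have uniformly bounded inverses, and their corners converge. We have $O(r'_l)\subset O(\e_l,a_l)$, and by (\ref{limit}) both tend to $O(r(t))$. Proposition~\ref{tubes} gives a contradiction.

Fix such an $\e$. By Lemma~\ref{same}, gluing along $O(\e,r(t))$ gives a continuous family of rough metrics on $M$. Let $g'_t$ be a close smooth approximation of it. Then item 1 holds.

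For $t\in Y$ we have $r(t)=0$, and each extended operator is the direct sum of its Dirac part and an operator on $N$. Letting all $a_i$ go from $0$ to $-1$, we deform the rough family over $Y$, through metrics with invertible Dirac operator, to a family conformal to $\hat g_t$. A conformal deformation leads on to $\hat g_t$. A linear one leads from $\hat g_t$ to $g_t$, since we may take $L$ so large and $\tau$ so small that these metrics are as close as we like. Smoothing this homotopy proves item 2.
\end{proof}

\section{Completeness of the index obstruction}

\begin{thm}\label{main1}
The manifold $M$ has a smooth $\Gamma$-invariant metric whose Dirac operator is invertible over $A$ if and only if $\alpha(M)=0$ in $KO_n(A)$.
\end{thm}

\begin{proof}
Necessity is clear. If $\alpha(M)=0$, then Proposition~\ref{perturb} for a one-point space $X$ gives an invertible operator $D_g+K$. Apply Theorem~\ref{approx} with $N=0$.
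\end{proof}

\begin{thm}\label{main2}
For every $g_0\in\Ri$ and every $k\ge0$ the map
$$
\inddiff:\pi_k(\Ri,g_0)\to KO_{n+k+1}(A)
$$
is bijective.
\end{thm}

\begin{proof}
Let $X$ be the $(k+1)$-disc.

{\em Injectivity.} Let $g_t$ be a family over $X$ which lies in $\Ri$ on $\partial X$ and has zero index. Take $K_t$ from Proposition~\ref{perturb}, and apply Theorem~\ref{approx} with $N=0$ and $Y=\partial X$. We find that $g|_{\partial X}$ is homotopic in $\Ri$ to a map which extends over $X$ inside $\Ri$. This proves injectivity, also for $k=0$.

{\em Surjectivity.} Represent a given class by a family $L_t$ as in Lemma~\ref{finite}. Let $b(t)$ be the distance from $t$ to $\partial X$. On $N_m\oplus N_m^{\op}$ the operator
$$
\Lambda_t=\begin{pmatrix}L_t&b(t)\\ b(t)&-L_t\end{pmatrix}
$$
is admissible. It is invertible, because its square is $L_t^2+b(t)^2$. Hence the family $-L_t$ on $N_m^{\op}$ has index $-\ind L$.

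Apply Lemma~\ref{absorb} to $D_{g_0}\oplus\Lambda_t$, with $N=N_m^{\op}$. We obtain invertible operators $\bigl((D_{g_0}+K_t)\oplus0\bigr)+T_t$, where
$$
K_t=w_t(L_t-\sigma)w_t^*,\qquad T_t=\begin{pmatrix}0&b(t)w_t\\ b(t)w_t^*&-L_t\end{pmatrix}.
$$
Theorem~\ref{approx} with $Y=\{t_0\}$ gives metrics $g'_t$ such that $D_{g'_t}\oplus(-L_t)$ becomes invertible after a compact perturbation which vanishes on $\partial X$. So $g'_t\in\Ri$ on $\partial X$, and $\ind D_{g'}=\ind L$. Finally, $g'_{t_0}$ is joined to $g_0$ by a path in $\Ri$.
\end{proof}

\begin{cor}
Let $M'$ be a closed connected spin manifold of dimension $n\ge3$ with fundamental group $\pi$.

{\bf 1.} Zero lies in the $L^2$-spectrum of the Dirac operator on the universal covering for every metric on $M'$ if and only if the index in $KO_n(C^*_r\pi)$ is non-zero.

{\bf 2.} There is a metric whose Dirac operators, twisted by all flat orthogonal Hilbert bundles, have a common spectral gap at zero if and only if the index in $KO_n(C^*_{\max}\pi)$ is zero.

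{\bf 3.} If the index in $KO_n(\R)$ is zero, then the space of metrics on $M'$ without harmonic spinors has $\pi_k\cong KO_{n+k+1}(\R)$ for all $k\ge0$.
\end{cor}

\begin{proof}
For items 1 and 2 apply Theorem~\ref{main1} to the universal covering, with the regular and the universal representation of $\pi$. For item 3 apply both theorems with $\Gamma=1$.
\end{proof}

In particular, the manifolds of \cite{Sch}, which have zero index but no metric of positive scalar curvature, carry metrics as in item 2.

\begin{rem}
Let a finite group $G$ act effectively on $M'$ and on its spin structure. Take for $\Gamma$ the group of all lifts of its elements to the universal covering. Our theorems then describe the $G$-invariant metrics on $M'$. If $G$ has a fixed point, then $\Gamma=\pi\rtimes G$ and $KO_*(C^*\Gamma)=KO^G_*(C^*\pi)$. This is the real form of the situation of \cite{Tro}, where the group acts on the coefficient algebra.

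Theorem~\ref{main2} does not extend to all compact groups: the invariant metrics on ${\rm Spin}(n+1)/{\rm Spin}(n)$ form a ray. It also fails for $n=2$, since every metric on $S^2$ is conformally round.
\end{rem}

\section{Harmonic spinors}

Now let $\Gamma=1$ and $A=\R$, so that $M$ is closed. Recall \cite{LM} that $KO_n(\R)$ is the Grothendieck group of finite-dimensional graded $\Cl$-modules, modulo the modules which carry an admissible symmetry. The latter are the restrictions of graded modules over the next Clifford algebra. They are exactly the multiples of one graded $\Cl$-module $N_0$. The class of $\ker D_g$ in this group is $\alpha(M)$.

\begin{thm}\label{main3}
Let $M$ be a closed connected spin manifold of dimension $n\ge3$. A finite-dimensional graded $\Cl$-module $N$ is isomorphic to $\ker D_g$ for some smooth metric $g$ if and only if its class in $KO_n(\R)$ is $\alpha(M)$. In particular, $\dim\ker D_g$ is unbounded as $g$ varies.
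\end{thm}

\begin{proof}
Only sufficiency needs a proof. Fix a metric $g$. By assumption
$$
\ker D_g\oplus N_0^{\,a}\cong N\oplus N_0^{\,b}
$$
for some $a$ and $b$. The orthogonal complement of $\ker D_g$ is an infinite sum of $D_g$-invariant copies of $N_0$. Replace $D_g$ by zero on $a$ of them, and then by a symmetry on the summand $N_0^{\,b}$. We get an admissible operator $K$ of finite rank such that $\ker(D_g+K)$ is a copy of $N$.

Let $\iota:N^{\op}\to E$ be the inclusion of this copy; it is odd. Let $X$ be the unit ball in the finite-dimensional space of admissible operators on $N$. For $t\in X$ the operator
$$
P_t=\begin{pmatrix}D_g+K+\iota t\iota^*&\iota\\ \iota^*&0\end{pmatrix}
$$
on $E\oplus N^{\op}$ is invertible, and $\crn P_t=-t$. Theorem~\ref{approx} gives smooth metrics $g'_t$ and invertible operators
$$
P'_t=\begin{pmatrix}D_{g'_t}&c_t\iota\\ \iota^*c_t&0\end{pmatrix},\qquad \|t+\crn P'_t\|<1.
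$$
The corner is admissible and continuous in $t$. By Brouwer's theorem the map $t\mapsto t+\crn P'_t$ has a fixed point, and there $\crn P'_t=0$.

For this $t$ and any $\xi\in N^{\op}$, the vector $(P'_t)^{-1}(0,\xi)$ has the form $(\psi,0)$. This means that $D_{g'_t}\psi=0$ and $\iota^*c_t\psi=\xi$. So the map $\iota^*c_t:\ker D_{g'_t}\to N^{\op}$ is surjective. It is injective because $P'_t$ is. Being odd and $\Cl$-linear, it identifies $\ker D_{g'_t}$ with $N$.
\end{proof}

\end{document}
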